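# An SDP Relaxation for the Two-Body Fermionic Hamiltonian Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the largest eigenvalue of a traceless Hamiltonian with quadratic and quartic terms in $n$ Majorana operators. The best worst-case guarantee known to us is the $O(n\log n)$-approximation of Bravyi, Gosset, König and Temme. We give an SDP relaxation that approximates the eigenvalue within a factor $O(\log n)$, and a randomized rounding algorithm that prepares a state with this guarantee in quantum polynomial time. This matches the best known ratio for binary quadratic programming, which is a special case. The relaxation rests on a structure theorem: the four-point correlations of every fermionic state are the sum of a term generated by a positive semidefinite matrix and a remainder whose flattenings all have norm at most an absolute constant. We also obtain a classical algorithm that outputs a Gaussian state with ratio $O(n^{3/4}\log n)$.

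## 1 Introduction

Systems of interacting electrons are described by fermionic Hamiltonians with one-body and two-body terms. Examples include molecules, the Hubbard model and the Sachdev–Ye–Kitaev (SYK) model. A basic computational task is to estimate their extreme energy and to prepare a state that comes close to it.

Formally, let $n\ge4$ be even. Let $c_1,\dots,c_n$ be Hermitian operators on $\mathbb C^{2^{n/2}}$ with $c_p^2=1$ and $c_pc_q=-c_qc_p$ for $p\ne q$. An instance consists of a real antisymmetric matrix $V$ and a real alternating tensor $W$, which define

$$H=H_2+H_4,\qquad H_2=\sum_{p,q}V_{pq}\,ic_pc_q,\qquad H_4=\sum_{p,q,r,s}W_{pqrs}(ic_pc_q)(ic_rc_s).$$

The *two-body fermionic Hamiltonian problem* is

$$\lambda_{\max}(H)=\max\{\operatorname{tr}(\rho H):\ \rho\succeq0,\ \operatorname{tr}\rho=1\}.\tag{FH}$$

The ground state problem is obtained by negating $H$. The quadratic part can be removed by homogenization (see Corollary 2), so we mostly take $H=H_4\ne0$.

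**Our approach.** The *correlation tensor* $T$ of a state $\rho$ has entries $T_{pqrs}=\operatorname{tr}(\rho\,(ic_pc_q)(ic_rc_s))$ for distinct indices, and zero otherwise. Thus $\operatorname{tr}(\rho H_4)=\langle W,T\rangle$. We relax $T$ to a sum of two terms.

For a symmetric operator $G$ on the space $\mathcal A$ of real antisymmetric $n\times n$ matrices, define

$$G^\wedge_{pqrs}=G_{pqrs}-G_{prqs}+G_{psqr},\qquad (\operatorname{pt}G)_{pr}=\sum_qG_{pqrq}.$$

The tensor $G^\wedge$ is alternating. For a tensor $R$, let $\|R\|_\flat$ be the largest operator norm of a matrix obtained by splitting the legs of $R$ into two nonempty groups. Our relaxation consists of two semidefinite programs:

$$\alpha=\max\{\langle W,G^\wedge\rangle:\ G\succeq0,\ \operatorname{pt}G\preceq I\},\tag{FH-SDP1}$$

$$\beta=\max\{\langle W,R\rangle:\ R\text{ real and alternating},\ \|R\|_\flat\le1\}.\tag{FH-SDP2}$$

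Both have polynomial size and are bounded and strictly feasible. Together they form a relaxation up to a constant factor.

**Proposition 1.** *For every $W$, we have $\lambda_{\max}(H_4)\le17\alpha+67\beta$.*

**Hardness and existing approaches.** The operators $Z_j=ic_{2j-1}c_{2j}$ commute. Hence (FH) contains the maximization of $\sum_{j\ne l}a_{jl}x_jx_l$ over $x\in\{\pm1\}^{n/2}$. The best known ratio for that problem is $O(\log n)$ [6], and for some $\gamma>0$ the ratio $\log^\gamma n$ is quasi-NP-hard [3]. The algorithms for (FH) that we know of are of three kinds.

(i) *Worst-case instances.* Bravyi, Gosset, König and Temme [5] obtain ratio $O(\log n)$ for traceless two-local qubit Hamiltonians. For fermions they obtain $O(n\log n)$, using Gaussian states. This leaves open whether fermions also admit a logarithmic ratio. Gaussian states cannot provide one, since they lose a factor $\Omega(\sqrt n)$ on the SYK model [10, 11, 12].

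(ii) *Random instances.* Hastings and O'Donnell [11] obtain a constant ratio for the SYK model with high probability. Their analysis relies on the coefficients being independent Gaussians.

(iii) *Sparse instances.* The guarantees of [12, 13] depend on the number of terms in which each operator $c_p$ occurs.

**Connection to sparse integer least squares.** Our approach has parallels with the work of Del Pia and Zhou [8] on sparse $\{0,\pm1\}$ least squares. Their sufficient condition for exact recovery writes a matrix as a positive semidefinite part plus a part of small norm. The first part absorbs the strongly correlated directions, so no incoherence assumption is needed. We prove a similar splitting for correlation tensors, where the strongly correlated directions are mean-field fluctuations.

Their rounding algorithm combines a truncated Gaussian sample, in the style of [6], with an independent random selection of coordinates. Ours uses the same two devices, one for each part of the decomposition. Our selection probability is uniform, and the selected coordinates control a unitary evolution.

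**Our contributions.**

1. *A logarithmic approximation for (FH).* We approximate $\lambda_{\max}(H)$ within $O(\log n)$ in classical polynomial time, and prepare a state with this ratio in quantum polynomial time. No assumption is made on the coefficients. To the best of our knowledge, no ratio $o(n)$ was known.

2. *A decomposition of correlation tensors.* Every state satisfies $T=G^\wedge+R$ with $G\succeq0$, $\operatorname{pt}G\preceq17I$ and $\|R\|_\flat\le67$.

3. *A better ratio for Gaussian states.* In the setting of [5], where a classical algorithm must output a Gaussian state, we improve $O(n\log n)$ to $O(n^{3/4}\log n)$.

**Related work.** The program (FH-SDP1) and its rounding are essentially those of [5]. Positivity of squares of cubic operators is a classical representability condition [9], and is used for norm bounds in [7, 11]. Pairing some operators with ancillas and evolving for a short time is the idea of Hastings and O'Donnell [11]; see also [2] for qubits. Lemma 2 is an elementary tensor network bound in the spirit of [15]. What is new here is the decomposition, the program (FH-SDP2), the worst-case analysis of the evolution in the norm $\|\cdot\|_\flat$, and the comparison of $\alpha$ with $\beta$.

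**Organization of this paper.** Section 2 presents the algorithm. Section 3 gives the decomposition and derives Proposition 1. Section 4 treats Gaussian states and the tightness of the relaxation. The longer proofs are in Appendices A–C.

**Notation.** *Tensors.* We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_F$ for the entrywise inner product and norm, and $\|\cdot\|$ for the operator norm. A tensor $N$ that is antisymmetric in its first two and in its last two legs acts on $\mathcal A$ by $(NY)_{pq}=\sum_{r,s}N_{pqrs}Y_{rs}$. We write $N(v)=\sum_pv_pN_{p\cdots}$. Every $G\succeq0$ has the form $\sum_jB_j\otimes B_j$ with $B_j\in\mathcal A$, and then $\operatorname{pt}G=\sum_jB_jB_j^\top$. For alternating $W$ we have $\langle W,G^\wedge\rangle=3\langle W,G\rangle$.

*Gaussian states.* We use the following standard facts [4]. For each $X\in\mathcal A$ with $\|X\|\le1$ there is an efficiently preparable Gaussian state $\rho_X$ with $\operatorname{tr}(\rho_X\,ic_pc_q)=X_{pq}$ for $p\ne q$. By Wick's formula, its correlations of degree $2k$ are homogeneous of degree $k$ in $X$, and its correlation tensor is $(X\otimes X)^\wedge$. Measuring some $ic_pc_q$ and discarding modes both preserve Gaussianity, and their effect on $X$ is classically computable.

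## 2 A randomized algorithm for (FH)

The algorithm rounds one of the two programs, chosen at random. We fix

$$\ell=\sqrt{20\ln n},\qquad L=576,\qquad J=\lceil\log_2n\rceil+2,\qquad \theta=\frac1{100L^2J}.$$

> **Algorithm 1.** Randomized rounding for (FH)
>
> **Input:** feasible solutions $G,R$ with $\langle W,G^\wedge\rangle\ge\alpha/2$ and $\langle W,R\rangle\ge\beta/2$.
>
> **Output:** a state on $c_1,\dots,c_n$.
>
> Run one of the following branches, each with probability $1/2$.
>
> *Gaussian branch.*
> 1. Write $G=\sum_jB_j\otimes B_j$ and sample $X=\sum_jg_jB_j$ with independent $g_j\sim\mathcal N(0,1)$.
> 2. Return $\rho_{X/\ell}$ if $\|X\|\le\ell$, and the maximally mixed state otherwise.
>
> *Sampling branch.*
> 1. Put each $p\in[n]$ in a set $C$ independently with probability $1/4$. Let $S=[n]\setminus C$.
> 2. Let $R'$ agree with $R$ on the entries with exactly one index in $C$, and vanish elsewhere.
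> 3. Adjoin Majorana operators $\sigma_1,\dots,\sigma_n$. Set $\gamma_p=\sigma_p$ for $p\in C$ and $\gamma_p=c_p$ for $p\in S$.
> 4. Let $K=\sum R'_{pqrs}\gamma_p\gamma_q\gamma_r\gamma_s$ and $\omega=2^{-n}\prod_{p\in C}(1+ic_p\sigma_p)$.
> 5. Return $e^{-i\theta K}\omega\,e^{i\theta K}$ with the ancillas discarded.

By the output state we mean the average over the random choices. The following guarantee is proved in Appendix A.

**Theorem 1.** *The output of the Gaussian branch has energy at least $\alpha/(50\ln n)$ with respect to $H_4$. The output of the sampling branch has energy at least $8\theta\beta$. In both outputs, all monomials in the $c_p$ of degree two or six have expectation zero.*

Combining this with Proposition 1 gives our main result.

**Corollary 2.** *There is an absolute constant $C_0$ such that, for every instance $H=H_2+H_4$:*

*(i) a classical polynomial-time algorithm computes $\nu$ with $\lambda_{\max}(H)\le\nu\le C_0\log n\cdot\lambda_{\max}(H)$;*

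*(ii) a quantum polynomial-time algorithm prepares $\rho$ with $\operatorname{tr}(\rho H)\ge\lambda_{\max}(H)/(C_0\log n)$.*

*Proof.* Add two operators $c_{n+1},c_{n+2}$ and let $Z=ic_{n+1}c_{n+2}$. The Hamiltonian $H'=H_4+ZH_2$ is purely quartic, and it equals $H$ on the subspace $Z=1$. Let $W,\alpha,\beta,G,R$ refer to $H'$, and put $\nu=34\langle W,G^\wedge\rangle+134\langle W,R\rangle$. By Proposition 1,

$$\lambda_{\max}(H)\le\lambda_{\max}(H')\le\nu\le134(\alpha+\beta).$$

Run Algorithm 1 on $H'$ to obtain $\rho'$, and measure $Z$. If the outcome is $1$, discard the two added operators. Otherwise return the maximally mixed state, whose energy is zero. The resulting energy is

$$\tfrac12\operatorname{tr}(\rho'(1+Z)H)=\tfrac12\operatorname{tr}(\rho'H')+\tfrac12\operatorname{tr}(\rho'(H_2+ZH_4)).$$

By Theorem 1, the last term vanishes and the first is $\Omega((\alpha+\beta)/\log n)$. This proves (ii), and also the upper bound in (i). ∎

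*Remark.* The operator $K$ is a sum of $O(n^4)$ Pauli operators with bounded coefficients, so $e^{-i\theta K}$ can be implemented to inverse-polynomial accuracy in polynomial time [14]. This accuracy suffices because $\|H_4\|\le n^2\|W\|_F\le n^3\alpha$, by (1) in Appendix A. We have not optimized the constants. As in [5], the particle number is not constrained.

## 3 A decomposition of correlation tensors

### 3.1 Two positivity conditions

The decomposition uses only two properties of a state. For a tensor $U$ of order three, let $U_q$ be the matrix $(U_{qrs})_{r,s}$.

**Lemma 1.** *Let $T$ be the correlation tensor of a state $\rho$. Then $T\succeq-2I$ on $\mathcal A$. Moreover, for every unit vector $v\in\mathbb R^n$ and every real alternating $U$ of order three,*

$$\langle T(v),U\rangle^2\le6\|U\|_F^2+9\sum_q\langle U_q,TU_q\rangle.$$

*Proof.* For $Y\in\mathcal A$, let $Q(Y)=i\sum Y_{pq}c_pc_q$. Quadratic monomials that share exactly one index anticommute. Hence

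$$0\le\operatorname{tr}(\rho\,Q(Y)^2)=2\|Y\|_F^2+\langle Y,TY\rangle.$$

Next let $\xi=i\sum U_{qrs}c_qc_rc_s$, which is Hermitian. Two cubic monomials commute if they share one or three indices, and anticommute otherwise. In $\xi^2$, the pairs sharing three indices contribute $6\|U\|_F^2$. The terms of $\xi$ that contain $c_q$ sum to $3c_qQ(U_q)$. So the pairs sharing only $q$ contribute nine times the quartic part of $Q(U_q)^2$. The right-hand side of the claimed inequality is therefore $\operatorname{tr}(\rho\xi^2)$.

Finally, $c(v)=\sum v_pc_p$ is a Hermitian unitary, and $\langle T(v),U\rangle=\frac i2\operatorname{tr}(\rho[c(v),\xi])$. The claim follows by Cauchy–Schwarz. ∎

### 3.2 Main theorem for the decomposition

The positive semidefinite part is obtained by thresholding the spectrum of $T$. Write $x_+=\max\{x,0\}$.

**Theorem 3.** *Let $T$ be the correlation tensor of a state, viewed as an operator on $\mathcal A$. Let $G=(T-20I)_+$ and $R=T-G^\wedge$. Then*

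$$\operatorname{pt}G\preceq17I\qquad\text{and}\qquad\|R\|_\flat\le67.$$

The proof is in Appendix B. Proposition 1 follows, since $G/17$ and $R/67$ are feasible for the two programs.

*Remark.* Theorem 3 is an approximate Wick formula for arbitrary states. The term $G^\wedge$ has the form of an average of Gaussian correlation tensors. Its eigenvalues can be of order $n$, while the remainder is bounded independently of $n$.

## 4 Consequences for Gaussian states and for the relaxation

### 4.1 Rounding to Gaussian states

The Gaussian branch is entirely classical. Its ratio is determined by how much larger $\beta$ can be than $\alpha$.

**Theorem 4.** *For every $W$, we have $\beta=O(n^{3/4}\alpha)$. Consequently, given $H=H_2+H_4$, a classical randomized polynomial-time algorithm outputs the covariance matrix of a Gaussian state whose expected energy is $\Omega\big(\lambda_{\max}(H)/(n^{3/4}\log n)\big)$.*

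The proof is in Appendix C. In view of the SYK model, the best exponent for Gaussian states lies between $1/2$ and $3/4$. We do not determine it.

### 4.2 Tightness of the relaxation

**Proposition 2.** *There are instances with $\alpha=\Omega(\log n)\cdot\lambda_{\max}(H_4)>0$.*

*Proof.* By [1], there are coefficients $a_{jl}$ and unit vectors $u_1,\dots,u_{n/2}$ with

$$\sum_{j\ne l}a_{jl}\langle u_j,u_l\rangle=\Omega(\log n)\max_{x\in\{\pm1\}^{n/2}}\sum_{j\ne l}a_{jl}x_jx_l>0.$$

Take $H_4=\sum_{j\ne l}a_{jl}Z_jZ_l$, so that the maximum on the right is $\lambda_{\max}(H_4)$. Let $B_k\in\mathcal A$ be block diagonal with $(B_k)_{2j-1,2j}=(u_j)_k$. Then $G=\sum_kB_k\otimes B_k$ has $\operatorname{pt}G=I$, and $\langle W,G^\wedge\rangle$ equals the left-hand side. ∎

The worst-case gap of our relaxation is therefore $\Theta(\log n)$.

## Appendix A. Proof of Theorem 1

### A.1 The Gaussian branch

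Let $\Pi$ be the projector onto the positive eigenspace of $W$ in $\mathcal A$. The partial trace of the identity of $\mathcal A$ is $\frac{n-1}2I$, so $2\Pi/n$ is feasible for (FH-SDP1). Since $\operatorname{tr}W=0$, the trace norm of $W$ is $2\langle W,\Pi\rangle$. Hence

$$\|W\|_F\le2\langle W,\Pi\rangle\le n\alpha/3.\tag{1}$$

The matrix Gaussian series bound [16, Theorem 4.1] states that, for Hermitian $n\times n$ matrices $A_j$ with $\sum A_j^2\preceq I$,

$$\mathbb P\Big(\Big\|\sum_jg_jA_j\Big\|\ge t\Big)\le2ne^{-t^2/2}.$$

With $A_j=iB_j$ it gives $\mathbb P(\|X\|>\ell)\le2n^{-9}$. Also $\mathbb E\,X\otimes X=G$ and $\mathbb E\|X\|_F^4\le3(\operatorname{tr}G)^2\le3n^2$. By Cauchy–Schwarz and (1),

$$\mathbb E\big[3|\langle X,WX\rangle|\,\mathbf 1_{\|X\|>\ell}\big]\le n\alpha\cdot\sqrt3\,n\cdot\sqrt2\,n^{-9/2}\le\alpha/10.$$

The energy of the output is thus at least $(\alpha/2-\alpha/10)/\ell^2=\alpha/(50\ln n)$. Correlations of degree two or six are odd in $X$, so they average to zero.

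### A.2 Contractions and commutators

We allow complex tensors. The norm $\|\cdot\|_\flat$ is invariant under permuting legs and is at most $\|\cdot\|_F$. It does not increase when a leg is restricted to a subset of $[n]$, or when some legs are antisymmetrized by averaging. In particular $\|R'\|_\flat\le4$, since $R'$ is a sum of four restrictions of $R$.

**Lemma 2.** *Let $X\circ_mY$ be a contraction of $m\ge1$ legs of $X$ with $m$ legs of $Y$, in which each tensor keeps at least one free leg. Then $\|X\circ_mY\|_\flat\le\|X\|_\flat\|Y\|_\flat$.*

*Proof.* Split the free legs into nonempty sets of inputs and outputs. After possibly exchanging $X$ and $Y$, the tensor $X$ has an input leg and $Y$ has an output leg.

The flattening is then a product of two matrices. The first is $X$, mapping its inputs to its outputs and the contracted legs, tensored with an identity. The second is $Y$, mapping its inputs and the contracted legs to its outputs, tensored with an identity. Both flattenings have two nonempty sides. ∎

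Fix the set $C$. Let $\mathcal M$ be the algebra generated by $\gamma_1,\dots,\gamma_n$. Let $\tau$ be the normalized trace, and write $\|P\|_2^2=\tau(P^\dagger P)$.

For an alternating $X$ of order $k$, let $\gamma[X]=\sum X_{a_1\dots a_k}\gamma_{a_1}\cdots\gamma_{a_k}$. Then $\|\gamma[X]\|_2=\sqrt{k!}\,\|X\|_F$. Let $Y$ be alternating of order $l$. Grouping pairs of monomials by the number $m$ of shared indices gives

$$\gamma[X]\gamma[Y]=\sum_m\pm\,m!\binom km\binom lm\,\gamma[\operatorname{Alt}(X\circ_mY)],\tag{2}$$

where the signs depend only on $k,l,m$.

Define $\mathcal DP=i[K,P]$ and $P(t)=e^{itK}Pe^{-itK}$. The map $\mathcal D$ is a derivation, and $P\mapsto P(t)$ preserves $\tau$ and $\|\cdot\|_2$. A quartic monomial commutes with any monomial with which it shares an even number of indices. So (2) yields

$$[K,\gamma[X]]=\pm8k\,\gamma[\operatorname{Alt}(R'\circ_1X)]\pm8k(k-1)(k-2)\,\gamma[\operatorname{Alt}(R'\circ_3X)].\tag{3}$$

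Consequently $\mathcal D^j\gamma_q=\sum_k\gamma[X^{j,k}_q]$, with $k$ odd and $k\le2j+1$. We regard $X^{j,k}$ as a tensor of order $k+1$ whose first leg is $q$, and set

$$N_j=\sum_k\sqrt{k!}\,\|X^{j,k}\|_\flat.$$

Each slice satisfies $\|X_q^{j,k}\|_F\le\|X^{j,k}\|_\flat$. Hence $\|\mathcal D^j\gamma_q\|_2\le N_j$.

**Lemma 3.** *For every $j\ge0$, we have $N_j\le L^j(j!)^2$. Moreover, $X^{j,1}_{r,p}=0$ for $r\in S$ and $p\in C$.*

*Proof.* The tensor $X^{0,1}$ is the identity matrix, so $N_0=1$. In both contractions in (3), the leg $q$ stays free, and so does at least one leg of $R'$. By Lemma 2, a component of degree $k$ has its contribution to the weighted sum multiplied by at most

$$\|R'\|_\flat\left(8k\sqrt{(k+1)(k+2)}+\frac{8k(k-1)(k-2)}{\sqrt{k(k-1)}}\right)\le64(k+2)^2,$$

where the second term is absent for $k=1$. At step $j$ we have $k+2\le2j+1\le3j$. Therefore $N_j\le576j^2N_{j-1}$.

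For the second claim, let $x=X^{j,1}_{r,p}=\tau(\gamma_p\mathcal D^j\gamma_r)$. The automorphism that negates all $\gamma_a$ with $a\in C$ sends $K$ to $-K$. It gives $x=(-1)^{j+1}x$. The linear anti-automorphism that reverses the order of every monomial fixes $K$, and hence anticommutes with $\mathcal D$. It gives $x=(-1)^jx$. Thus $x=0$. ∎

### A.3 The sampling branch

Let $T(t)$ be the correlation tensor of $c_1,\dots,c_n$ in the state $e^{-itK}\omega e^{itK}$.

**Lemma 4.** *For every $C$, we have $\|T(\theta)-48\theta R'\|_\flat\le803L^2\theta^2$.*

*Proof.* We first express $T(t)$ through traces in $\mathcal M$. We then bound its Taylor coefficients and its Taylor remainder.

**Step A. The blocks of $T(t)$.** For $p\in C$, the operator $c_p$ commutes with $K$, and $\omega c_p=-i\omega\sigma_p$. Also $\operatorname{tr}(\omega P)=\tau(P)$ for $P\in\mathcal M$.

Consider distinct indices $a_1,\dots,a_4$, of which exactly the first $h$ lie in $C$. These facts give

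$$T_{a_1a_2a_3a_4}(t)=\epsilon_h\,\tau\big(\gamma_{a_1}\cdots\gamma_{a_h}\,(\gamma_{a_{h+1}}\cdots\gamma_{a_4})(t)\big),\tag{4}$$

where $|\epsilon_h|=1$ and $\epsilon_1=i$. This vanishes for $h=0$ and for $h=4$. So $T(t)$ is a sum of four, six and four signed leg permutations of the blocks with $h=1,2,3$, respectively. Clearly $T(0)=0$.

For $h=1$, we rewrite (4) as $T_{pqrs}(t)=i\tau(\gamma_p(-t)\gamma_q\gamma_r\gamma_s)$. We have $[K,\gamma_p]=-8\sum R'_{pabc}\gamma_a\gamma_b\gamma_c$ and $(\gamma_q\gamma_r\gamma_s)^2=-1$. The derivative of this block at zero is therefore $48R'_{pqrs}$.

For $h=2$ the derivative at zero vanishes, because $\mathcal D(\gamma_r\gamma_s)$ is homogeneous of degree four. For $h=3$ it is a multiple of an entry of $R'$ with three indices in $C$, which is zero. Hence $T'(0)=48R'$.

**Step B. Higher derivatives.** Let $j\ge1$. For $h=1$ and $h=3$, the $j$-th derivative at zero is a restriction of $6X^{j,3}$, up to a phase and the order of the legs. Its $\flat$-norm is at most $\sqrt6N_j$.

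For $h=2$, let $p,q\in C$ and $r,s\in S$. Up to a phase, the derivative is twice the $(p,q)$ entry of the degree-two coefficient tensor of

$$\mathcal D^j(\gamma_r\gamma_s)=\sum_{a=0}^j\binom ja(\mathcal D^a\gamma_r)(\mathcal D^{j-a}\gamma_s).$$

By (2), components of degrees $k$ and $l$ contribute only if $k=l$ or $|k-l|=2$, with $m=(k+l-2)/2$ contracted legs. The numerical coefficient is $k\cdot k!$ in the first case and $\max\{k,l\}!/2$ in the second. In both cases it is at most $(2j+1)\sqrt{k!\,l!}$.

If $m=0$, then $k=l=1$, and the term vanishes on this block by the second claim of Lemma 3. If $m\ge1$, Lemma 2 applies, since the legs $r$ and $s$ are free.

Lemma 3 and the inequality $\sum_a\binom ja^{-1}\le3$ give

$$\sum_a\binom jaN_aN_{j-a}\le3L^j(j!)^2.\tag{5}$$

So this block has $\flat$-norm at most $6(2j+1)L^j(j!)^2$. Adding the fourteen blocks, we obtain

$$\|T^{(j)}(0)\|_\flat\le\big(8\sqrt6+36(2j+1)\big)L^j(j!)^2\le128j\,L^j(j!)^2.$$

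**Step C. The remainder.** For unitary $u$ we have $|\tau(uPP')|\le\|P\|_2\|P'\|_2$, and the evolution preserves $\|\cdot\|_2$. By the formulas above and (5), every entry of $T^{(J)}(t)$ has modulus at most $3L^J(J!)^2$, for all $t$. Therefore $\|T^{(J)}(t)\|_\flat\le3n^2L^J(J!)^2$.

Since $JL\theta\le1/4$, we have $j!(L\theta)^j\le2(L\theta)^24^{2-j}$ for $2\le j\le J$. Taylor's formula now gives

$$\|T(\theta)-48\theta R'\|_\flat\le(L\theta)^2\Big(256\sum_{j\ge2}j\,4^{2-j}+6n^24^{2-J}\Big)\le(L\theta)^2\Big(256\cdot\frac{28}9+6\Big).$$

The last factor is less than $803$. ∎

We can now finish the proof of Theorem 1. The tensor $T(\theta)-48\theta R'$ is real and alternating. By the definition of $\beta$ and Lemma 4, its inner product with $W$ is at least $-803L^2\theta^2\beta$.

Each entry of $R$ is kept in $R'$ with probability $4\cdot\frac14(\frac34)^3=\frac{27}{64}$. Since $J\ge4$, the expected energy is at least

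$$48\theta\cdot\frac{27}{64}\cdot\frac\beta2-803L^2\theta^2\beta=\theta\beta\Big(10.125-\frac{8.03}J\Big)\ge8\theta\beta.$$

Finally, consider the antilinear automorphism that fixes each $c_p$ and negates each $\sigma_p$. It fixes $\omega$ and $iK$, and hence the evolved state. A Hermitian monomial in the $c_p$ of degree two or six carries a factor $i$, so it is negated. Its expectation is therefore zero. ∎

## Appendix B. Proof of Theorem 3

For $P=\sum_jB_j\otimes B_j\succeq0$, define $\Phi_P(Y)=\sum_jB_jYB_j^\top$. This map is self-adjoint, preserves $\mathcal A$, and satisfies $\Phi_P(I)=\operatorname{pt}P$.

**Lemma 5.** *Let $P,G\succeq0$ and $\pi=\|\operatorname{pt}P\|$. As operators on $\mathcal A$,*

$$P^\wedge=P-2\Phi_P,\qquad\|\Phi_P\|\le\pi,\qquad\operatorname{pt}(\Phi_PG\Phi_P)\preceq\pi^2\|\operatorname{pt}G\|\,I.$$

*Proof.* The identity follows by expanding the definition of $P^\wedge$.

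Since the $B_j$ are antisymmetric, $\sum B_j^\top B_j=\operatorname{pt}P$. Cauchy–Schwarz then gives

$$|\langle Y',\Phi_P(Y)\rangle|=\Big|\sum_j\langle B_j^\top Y',YB_j^\top\rangle\Big|\le\pi\|Y'\|_F\|Y\|_F.$$

For the last claim, let $\mathbf B=(B_1\ B_2\ \cdots)$. Then $\|\mathbf B\|^2=\pi$ and $\Phi_P(Y)=\mathbf B(I\otimes Y)\mathbf B^\top$. It follows that $\Phi_P(Y)\Phi_P(Y)^\top\preceq\pi\Phi_P(YY^\top)$. Writing $G=\sum_lA_l\otimes A_l$, we get

$$\operatorname{pt}(\Phi_PG\Phi_P)=\sum_l\Phi_P(A_l)\Phi_P(A_l)^\top\preceq\pi\Phi_P(\operatorname{pt}G)\preceq\pi^2\|\operatorname{pt}G\|\,I.\qquad∎$$

For a unit vector $v$, let $Y_q=(ve_q^\top-e_qv^\top)/2$. For symmetric operators $N,P$ on $\mathcal A$ and an alternating tensor $A$, we have

$$N(v)_q=NY_q,\qquad\sum_q\langle Y_q,NY_q\rangle=v^\top(\operatorname{pt}N)v,\qquad\langle A(v),P^\wedge(v)\rangle=3\sum_q\langle AY_q,PY_q\rangle.\tag{6}$$

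The last identity holds because the three terms of $P^\wedge(v)$ are signed leg permutations of $P(v)$. For the same reason, $\|P^\wedge(v)\|_F\le3\|P(v)\|_F$.

**Step A. The positive semidefinite part.** For $\eta\ge20$, let $G=(T-\eta I)_+$ and $t(\eta)=\|\operatorname{pt}G\|$. Let $P=g(T)$, where $g(x)=(x-\eta)/x$ for $x>\eta$ and $g(x)=0$ otherwise. Then

$$TP=G,\qquad P^2\preceq P\preceq G/\eta,\qquad PGP\preceq G.$$

In particular, $\pi=\|\operatorname{pt}P\|\le t/\eta$.

Let $v$ be a top unit eigenvector of $\operatorname{pt}G$, and take $U=P^\wedge(v)$. By (6),

$$\langle T(v),U\rangle=3t,\qquad\|U\|_F^2\le9\,v^\top\operatorname{pt}(P^2)v\le9\pi.$$

Moreover $U_q=PY_q-2\Phi_PY_q$. We apply $\|x-2y\|^2\le3\|x\|^2+6\|y\|^2$ in the seminorm defined by $G$. With (6) and Lemma 5, this gives

$$\sum_q\langle U_q,GU_q\rangle\le3t+6\pi^2t.$$

Since $T\preceq\eta I+G$, Lemma 1 yields $9t^2\le9\pi(6+9\eta)+9(3t+6\pi^2t)$. If $t>0$, it follows that

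$$t\le12+\frac6\eta+\frac{6t^2}{\eta^2}\le12.3+0.015\,t^2.$$

This inequality fails at $t=17$, so $t(\eta)\ne17$ for all $\eta\ge20$. The function $t(\eta)$ is continuous and vanishes for large $\eta$. Therefore $t(20)<17$.

**Step B. The balanced flattenings of $R$.** From now on $\eta=20$. By Lemma 1, the spectrum of $N=T-G$ lies in $[-2,20]$. By Lemma 5, $R=N+2\Phi_G$, so the norm of $R$ on $\mathcal A$ is at most $20+34=54$. Since $R$ is alternating, this bounds every flattening with two legs on each side.

**Step C. The remaining flattenings.** Let $v$ be any unit vector, $U=R(v)$ and $u=\|U\|_F$. Then $U_q=NY_q+2\Phi_GY_q$, and $NGN=400G$. By (6) and Lemma 5,

$$\sum_q\langle U_q,GU_q\rangle\le2\cdot400\cdot17+8\cdot17^3\le231^2.$$

Lemma 1 now gives

$$\langle T(v),U\rangle\le\sqrt{186u^2+9\cdot231^2}\le14u+693.$$

By (6) and Cauchy–Schwarz in the seminorm defined by $G$,

$$|\langle G^\wedge(v),U\rangle|=3\Big|\sum_q\langle U_q,GY_q\rangle\Big|\le3\cdot231\sqrt{17}\le2858.$$

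Hence $u^2=\langle T(v)-G^\wedge(v),U\rangle\le14u+3551$, which means $u\le67$. This bounds every flattening with one leg on one side. ∎

## Appendix C. Proof of Theorem 4

Scale $W$ so that $\alpha=n$. By SDP duality, there is $M\succeq0$ with $\operatorname{tr}M=n$ and

$$3\langle Y,WY\rangle\le\operatorname{tr}(Y^\top MY)\qquad\text{for all }Y\in\mathcal A.$$

Both programs are invariant under orthogonal changes of basis, so we may assume that $M$ is diagonal. Put $m_p=1+M_{pp}$, so that $m_p\ge1$ and $\sum m_p=2n$. Let $D$ be the operator on $\mathcal A$ that multiplies the entry $(p,q)$ by $(m_p+m_q)/2$. Then $W\preceq D$.

For $\mu\ge1$, let $W_\mu$ and $D_\mu$ be the restrictions to the indices with $m_p\le\mu$. We have

$$\operatorname{tr}D_\mu\le n^2,\qquad\delta:=\|D_\mu\|_F\le n\sqrt{2\mu}.$$

Below, $\|\cdot\|_{S_k}$ denotes the Schatten $k$-norm.

**Step A. A Frobenius bound.** Write $E=D_\mu-W_\mu=\sum_jB_j\otimes B_j$, which is possible since $E\succeq0$. Let $\Phi_E$ act on all real matrices, and extend $W_\mu$ and $D_\mu$ by zero on symmetric matrices. Then

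$$\operatorname{tr}\Phi_E^3=\sum_{i,j,k}\big(\operatorname{tr}B_iB_jB_k\big)^2\ge0.\tag{7}$$

We have $(\Phi_EY)_{pq}=\sum_{r,s}E_{prqs}Y_{rs}$ and $W_{prqs}=-W_{pqrs}$. Therefore $\Phi_E=W_\mu+\Psi$, where $\Psi=\Phi_{D_\mu}$. The entries of $\Psi$ are a rearrangement of those of $D_\mu$, so $\|\Psi\|_F=\delta$.

Since $\Phi_E\preceq D_\mu+\Psi$, monotonicity of eigenvalues shows that the positive part of $\Phi_E$ has Schatten 3-norm at most $2\delta$. By (7), so does its negative part. Hence

$$\|W_\mu\|_{S_3}\le2^{4/3}\delta+\delta\le4\delta.$$

Also, $\operatorname{tr}W_\mu=0$ and $W_\mu\preceq D_\mu$ imply $\|W_\mu\|_{S_1}\le2n^2$. By Cauchy–Schwarz,

$$\|W_\mu\|_F^2\le\|W_\mu\|_{S_1}^{1/2}\|W_\mu\|_{S_3}^{3/2}=O(n^{5/2}\mu^{3/4}).$$

**Step B. Summing over scales.** For $j\ge1$, let $I_j=\{p:2^{j-1}\le m_p<2^j\}$. Then $|I_j|\le4n/2^j$.

Let $R$ be feasible for (FH-SDP2). Each slice of $R$ has Frobenius norm at most one. So the entries of $R$ with an index in $I_j$ have squares summing to at most $4|I_j|$.

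Group the entries of $W$ by the set $I_j$ that contains their index of largest weight $m_p$. This gives

$$\langle W,R\rangle\le\sum_{j\ge1}2\sqrt{|I_j|}\,\|W_{2^j}\|_F=O(n^{7/4})\sum_{j\ge1}2^{-j/8}=O(n^{3/4}\alpha).$$

For the algorithmic claim, repeat the proof of Corollary 2 using only the Gaussian branch. Every step preserves Gaussianity and can be simulated classically. The expected energy is $\Omega(\alpha/\log n)$, while $\lambda_{\max}(H)\le17\alpha+67\beta=O(n^{3/4}\alpha)$. ∎
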